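# Vanishing of μ at all large primes of degree one for rational Bianchi newforms and elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a weight two newform with trivial central character and rational eigenvalues, over $\mathbb Q$ or an imaginary quadratic field. We prove that the trivial branch of its $\mathfrak p$-adic $L$-function has $\mu=0$ for all but finitely many ordinary primes $\mathfrak p$ of degree one. In particular, every elliptic curve over $\mathbb Q$ satisfies Greenberg's $\mu=0$ conjecture at all but finitely many primes.

## 1. Introduction

Let $F$ be $\mathbb Q$ or an imaginary quadratic field, with ring of integers $\mathcal O$, class number $h_F$ and discriminant $D_F$. Fix a cuspidal newform $f$ over $F$ of weight $2$ (weight $(2,2)$ in the Bianchi case), level $\mathfrak N$ and trivial central character, with Hecke eigenvalues $a(\mathfrak m)\in\mathbb Z$.

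Let $\mathfrak p$ be a prime of degree one and norm $p\nmid 6h_FD_FN\mathfrak N$. For $n\ge1$, the ray class group modulo $\mathfrak p^n$ is $\mathcal G_n=\Delta\times\Gamma_n$, where $p\nmid|\Delta|$ and $\Gamma_n$ is cyclic of order $p^{n-1}$. For $F=\mathbb Q$ it is $(\mathbb Z/p^n)^\times/\{\pm1\}$. The modular symbols of $f$ give functions $\theta_n:\mathcal G_n\to\mathbb Z$, recalled in §2. Put
$$\Theta_n(\gamma)=\sum_{g\in\gamma\Delta}\theta_n(g)\qquad(\gamma\in\Gamma_n).$$

Suppose that $\mathfrak p$ is ordinary, and let $\alpha$ be the unit root of $X^2-a(\mathfrak p)X+p$. The functions $\alpha^{-n}(\theta_n-\alpha^{-1}\theta_{n-1})$ define a measure $\nu$ on $\varprojlim\mathcal G_n$. It has one branch for each character of $\Delta$. The trivial branch
$$L_{\mathfrak p}(f)\in\mathbb Z_p[[\Gamma]],\qquad \Gamma=\varprojlim\Gamma_n,$$
is the push-forward of $\nu$ to $\Gamma$. The equality $\mu(L_{\mathfrak p}(f))=0$ means that $p\nmid L_{\mathfrak p}(f)$.

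### Previous results

**Bianchi forms.** Kwon [Kw1, Theorem C], extending work of Kim and Sun [KS], treats forms $f$ that are neither CM nor base change, under a non-Eisenstein hypothesis. For a positive proportion of the ordinary primes, all principal, he obtains $\mu=0$ after twisting by some class group character and some power of the Teichmüller character. By Fourier inversion this says that $\nu\not\equiv0\pmod p$. Equivalently, $\mu=0$ on at least one unspecified branch among $|\Delta|\asymp p$. His later paper [Kw2] treats residual characteristic different from that of the tower, again with an unspecified character of $\Delta$.

**Elliptic curves over $\mathbb Q$.** Greenberg [Gr, Conjecture 1.11] predicts $\mu=0$ on the trivial branch when $E[p]$ is irreducible. The best general result I know is Chakravarthy's [Ch1]: $\mu\le1$ for all but finitely many ordinary $p$. If $L(E,1)\ne0$, interpolation gives $\mu=0$ at large non-anomalous primes; see also [Ch2]. Lin and Yin [LY] recently proved the conjecture at odd Eisenstein primes. At supersingular primes, Gajek-Leonard [GL] bounds $\mu^\pm$ under hypotheses on $\lambda^\pm$.

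### New results

**Theorem 1.** *For all but finitely many ordinary primes $\mathfrak p$ of degree one, $\mu(L_{\mathfrak p}(f))=0$.*

Compared with Kwon's theorem, the unspecified branch becomes the trivial branch, and the positive proportion becomes all but finitely many primes of degree one. CM forms and base changes are allowed, and no non-Eisenstein hypothesis is imposed.

**Corollary 2.** *Let $E/\mathbb Q$ be any elliptic curve. For all but finitely many primes $p$ the following hold over the cyclotomic $\mathbb Z_p$-extension.*

1. *If $p$ is ordinary, the $p$-adic $L$-function and the dual Selmer group of $E$ have $\mu=0$.*
2. *If $p$ is supersingular, both signed $p$-adic $L$-functions and both dual signed Selmer groups have $\mu=0$.*

Both follow from the next theorem, which does not require ordinarity. Put $\delta=1/3000$.

**Theorem 3.** *If $p$ is sufficiently large in terms of $f$ and $p^{1-\delta}\le n\log p\le2p^{1-\delta}$, then $\Theta_n$ is not constant modulo $p$.*

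We do not treat small primes, inert primes, other branches or irrational eigenvalues.

### Method and credits

We show that the integers $\Theta_n(\gamma)$ have mean square $O(p^{2-\delta})$. If they were all congruent modulo $p$, they would therefore be equal outside a set of density $O(p^{-\delta})$. We exclude this by correlating $\Theta_n$ with a function of small fourth moment. Taking $n$ as large as a power of $p$ is essential: a sieve saves a small power of $\log p^n$, and this is then a power of $p$.

Comparing archimedean size with divisibility by $p$ is the idea of [Ch1]. The sieve saving goes back to [EMS, Ho], and is used for related congruence sums in [BM, BBMM]. Section 3 adapts product-set arguments from [BKS, BGKS]. The correlation in §5 is a first moment in the style of [LR, KS, Kw1]. In §6, Lemma 8 is a case of superorthogonality [GPRY], and its use with valuations follows Chang [Cha].

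## 2. Preliminaries

Write $d=[F:\mathbb Q]$ and $w=|\mathcal O^\times|$, so that $N\xi=|\xi|^d$ for $\xi\in F$. Put
$$\lambda(\mathfrak m)=a(\mathfrak m)/\sqrt{N\mathfrak m},\qquad c(\mathfrak m)=a(\mathfrak m)/N\mathfrak m,$$
and extend both by zero to non-integral ideals. Identify $\mathcal O_{\mathfrak p}$ with $\mathbb Z_p$. Put $q=p^n$ and $e_q(x)=e^{2\pi ix/q}$.

### 2.1. Modular symbols

In the Bianchi case let $\mathbf f$ be the middle component of $f$. For $F=\mathbb Q$ let it be the real part of the adelic lift of $f$. Then $\mathbf f$ is a bounded function on $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\mathbb A)$, right invariant under $U_0(\mathfrak N)$. The Atkin–Lehner elements, and $\mathbf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ at infinity, act on it by signs. After scaling, its Fourier expansion is
$$\mathbf f\begin{pmatrix}y&x\\0&1\end{pmatrix}=\sum_{\xi\in F^\times}c(\xi y\mathfrak d)\,W(|\xi y_\infty|^d)\,\psi(\xi x); \tag{1}$$
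see [Hi, Theorem 6.1]. Here $\mathfrak d$ is the different and $\psi$ is the standard character of $\mathbb A/F$. The function $W(u)$ is a positive multiple of $ue^{-2\pi u}$ if $d=1$, and of $uK_0(4\pi\sqrt u)$ if $d=2$. We scale so that $V(u)=\int_u^\infty W(t)\,dt/t$ has $V(0)=1$. Then $0<V\le1$ and $V(u)\ll e^{-\sqrt u}$.

Let $\mathbf a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$, and let $\mathbf n=\left(\begin{smallmatrix}1&1/q\\0&1\end{smallmatrix}\right)$ at the place $\mathfrak p$. Let $\partial$ be a finite idele generating $\mathfrak d$, with $\partial_{\mathfrak p}=1$. The value $\mathbf f(\mathbf a(y/\partial)\mathbf n)$ depends only on $T=|y|_{\mathbb A}$ and the class $g$ of $y$ in $\mathcal G_n$. It equals
$$\Phi(T,g)=\sum_{\xi\in F^\times}c(\xi y)\,W\big(T\,N(\xi y)\big)\,e_q(\xi y_{\mathfrak p}), \tag{2}$$
where $N(\xi y)$ is the norm of the associated ideal.

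There are a sign and an element $g_0\in\mathcal G_n$ such that, with $\kappa=N(\mathfrak N\mathfrak d^2)$,
$$\Phi(T,g)=\pm\Phi\big((\kappa q^2T)^{-1},\,g_0g^{-1}\big). \tag{3}$$
To see this, multiply on the left by $\mathbf w\in\mathrm{PGL}_2(F)$ and use $\mathbf w\mathbf a(y)=\mathbf a(1/y)\mathbf w$. At a finite place $v\ne\mathfrak p$, write $\mathbf w=\mathbf a(x)\left(\begin{smallmatrix}0&-1\\x&0\end{smallmatrix}\right)$, where $x$ generates $\mathfrak N\mathcal O_v$. At $\mathfrak p$, use $\mathbf w\mathbf n\left(\begin{smallmatrix}1&0\\-q&1\end{smallmatrix}\right)=\mathbf a(-q^2)\mathbf n\,\mathbf a(-1)$.

Define
$$\varphi_n(g)=\int_0^\infty\Phi(T,g)\,\frac{dT}T.$$
Up to a fixed constant, this is the integral of the harmonic $1$-form of $f$ along a path joining two cusps. By Eichler–Shimura, multiplicity one and Manin–Drinfeld, all such integrals lie in one group $\Omega\mathbb Z$ with $\Omega\neq0$; see [Hi, §8] and [Ku] for the Bianchi case. The period $\Omega$ is independent of $\mathfrak p$ and $n$. Normalizing by canonical or Néron periods instead changes the symbols by a $p$-adic unit for all but finitely many $p$.

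Let $\varpi$ be the idele equal to $p$ at $\mathfrak p$ and $1$ elsewhere, and put $\theta_n(g)=\varphi_n(\varpi^ng)/\Omega$. The Hecke operator at $\mathfrak p$ gives
$$a(\mathfrak p)\theta_n(g)=\theta_{n-1}(g)+\sum_{g'\mapsto g}\theta_{n+1}(g')\qquad(n\ge1),$$
which is the distribution relation for $\nu$.

### 2.2. Theorem 3 implies Theorem 1 and Corollary 2

If $p\mid L_{\mathfrak p}(f)$, then $\Theta_n\equiv\alpha^{-1}\Theta_{n-1}\pmod p$ for all $n\ge2$. Since $\Gamma_1$ is trivial, every $\Theta_n$ is then constant modulo $p$. For large $p$ this contradicts Theorem 3, and Theorem 1 follows.

Now let $f$ be the newform of $E/\mathbb Q$, and let $p$ be a large supersingular prime. By [Po, Proposition 6.18], the Mazur–Tate element $\sum_\gamma\Theta_n(\gamma)[\gamma]\in\mathbb Z_p[\Gamma_n]$ is a multiple of the image of $L_p^+$ or $L_p^-$, according to the parity of $n$. The range in Theorem 3 contains both parities, so $p\nmid L_p^\pm$.

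Finally, for all but finitely many $p$, the characteristic ideal of each dual Selmer group in Corollary 2 contains the corresponding $p$-adic $L$-function. Without CM, this is [Ka, Theorem 17.4] and [Ko, Theorem 4.1], whose surjectivity hypothesis holds for large $p$ by Serre's open image theorem. With CM, it is [Ru, Theorem 12.3] and [PR]. This proves Corollary 2.

### 2.3. Hecke eigenvalues

Let $\tau$ be the divisor function on ideals, and let $\mathfrak l$ denote prime ideals. We use
$$|\lambda(\mathfrak m)|\le\tau(\mathfrak m),\qquad \sum_{N\mathfrak m\le X}\lambda(\mathfrak m)^2\asymp X,\qquad\sum_{N\mathfrak m\le X}\tau(\mathfrak m)^k\ll_k X(\log 2X)^{2^k-1} \tag{4}$$
for $X\geq1$. The first is the Ramanujan bound, which for weight two Bianchi forms is [ACC+, Theorem 1.0.2]. The second is the Rankin–Selberg estimate.

We also need
$$\sum_{N\mathfrak l\le z}\frac{1-|\lambda(\mathfrak l)|^{3/2}}{N\mathfrak l}\ge\frac1{36}\log\log z-O(1). \tag{5}$$
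For $0\le x\le2$ we have
$$1-x^{3/2}\ge1-\tfrac12(x+x^2)\ge\tfrac34(1-x^2)+\tfrac1{36}(1-x^2)^2.$$
As $s\to1^+$, the sum $\sum(1-\lambda(\mathfrak l)^2)N\mathfrak l^{-s}$ stays bounded, because $L(s,f\times f)$ has a simple pole. The adjoint lift is automorphic [GJ], so $L(s,\mathrm{Ad}f\times\mathrm{Ad}f)$ has a pole at $1$, also in the CM case. Hence
$$\sum(1-\lambda(\mathfrak l)^2)^2N\mathfrak l^{-s}\ge-\log(s-1)-O(1).$$
Take $s=1+1/\log z$. Since the coefficients are bounded, these sums differ by $O(1)$ from the sums over $N\mathfrak l\le z$ at $s=1$. This gives (5).

For a set $\Sigma$ of primes, let $M_\Sigma(X)$ be the sum of $c(\mathfrak m)^2$ over ideals prime to $\Sigma$ of norm at most $X$. Uniformly in $\Sigma$, $X$ and the integral ideals $\mathfrak u,\mathfrak v$,
$$\sum_{N\mathfrak n\le X,\ (\mathfrak n,\Sigma)=1}|c(\mathfrak{un})c(\mathfrak{vn})|\ll N(\mathfrak{uv})^{-1/3}M_\Sigma(X). \tag{6}$$
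Indeed, the Hecke relations give
$$|c(\mathfrak{un})|\le\sum_{\mathfrak e\mid(\mathfrak u,\mathfrak n)}N\mathfrak e^{-1}|c(\mathfrak u/\mathfrak e)c(\mathfrak n/\mathfrak e)|.$$
So $\mathfrak n\mapsto c(\mathfrak{un})$ has $\ell^2$-norm at most $\tau(\mathfrak u)^2N\mathfrak u^{-1/2}M_\Sigma(X)^{1/2}$ on this range. Now apply Cauchy–Schwarz.

### 2.4. Standing notation

From now on $p$ is large and
$$L=\log q\asymp p^{1-\delta},\qquad\sigma=\delta/20.$$
In particular $p=q^{o(1)}$. Implied constants may depend on $F$, $f$ and fixed parameters, but not on $\mathfrak p$ or $n$. Let $G\subset\mathbb Z_p^\times$ be the group of $(p-1)$-st roots of unity. It contains $\mathcal O^\times$.

Put $S(g)=\sum_{g'\in g\Delta}\varphi_n(g')$. This is a translate of $\Omega\Theta_n$. Write $\mathbb E^*$ for the average over $a\in(\mathbb Z/q)^\times$. On $\Delta$-invariant functions it agrees with the average over $\mathcal G_n$. Write $\mathbb E$ and $\|\cdot\|_r$ for the average and the $L^r$-norms on all of $\mathbb Z/q$. For nonnegative functions, $\mathbb E^*\le2\mathbb E$.

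Fix ideal class representatives $\mathfrak a_i$ with $\mathfrak a_i^{-1}\subset\mathcal O$, independently of $\mathfrak p$. Choose finite ideles $y_i$ generating $\mathfrak a_i$ whose classes lie in $\Delta$. This can be arranged by multiplying by an element of $1+p\mathbb Z_p$. Put $t_i=(y_i)_{\mathfrak p}\in\mathbb Z_p^\times$. Then
$$S(a)=\frac1w\sum_i\sum_{\eta\in G}\varphi_n(y_i\eta a),$$
and (2) gives
$$\int_{T_0}^\infty\Phi(T,y_ia)\frac{dT}T=\sum_{0\ne\xi\in\mathfrak a_i^{-1}}c(\xi\mathfrak a_i)\,V\big(T_0N(\xi\mathfrak a_i)\big)\,e_q(\xi t_ia). \tag{7}$$

We use three standard counting facts.

* A residue class modulo $\mathfrak p^k$ contains $O(1+X/p^k)$ elements of $\mathcal O$ of norm at most $X$.
* If a lattice of bounded rank has successive minima $s_j$ with respect to a symmetric convex body, the body contains $O(\prod(1+1/s_j))$ lattice points.
* For a full lattice, $\prod s_j\asymp\text{covolume}/\text{volume}$, by Minkowski's second theorem.

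## 3. Algebraic numbers close to $G$

Let $h$ be the absolute logarithmic height. Liouville's inequality says that $|x|_p\ge e^{-kh(x)}$ for nonzero $x\in\overline{\mathbb Q}_p$ of degree at most $k$ over $\mathbb Q$.

**Lemma 4.** *Fix $k\ge1$ and $0<s\le1/2$. Let $K\subset\overline{\mathbb Q}_p$ be a number field of degree at most $k$. Let $\mathcal U$ be the group of $x\in K^\times$ such that $|x-\eta(x)|_p\le q^{-s}$ for some, necessarily unique, $\eta(x)\in G$. Let $\mathcal U(\rho)$ be its subset of elements of height at most $\rho$, where $\rho\ge1$. The following hold uniformly in $K$.*

*(a) If $\rho\le Lp^{-s}$, then $\mathcal U(\rho)$ generates a group of rank at most $1/s$, and $|\mathcal U(\rho)|\ll\rho^{1/s}$.*

*(b) If $\rho=o(L)$, then $|\mathcal U(\rho)|\ll p\rho/L$.*

*Proof.* Put $c_0=s/(3k)$. By Liouville's inequality for differences, the homomorphism $x\mapsto\eta(x)$ is injective on $\mathcal U(c_0L)$. Hence $|\mathcal U(c_0L)|<p$.

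(a) Suppose that $\mathcal U(\rho)$ contains $j=\lfloor1/s\rfloor+1$ multiplicatively independent elements. Their products with exponents in $[0,c_0p^s/j]$ give $\gg p^{sj}$ elements of $\mathcal U(c_0L)$. This is impossible because $sj>1$, which proves the rank bound.

By Northcott's theorem, $K$ has $O(1)$ roots of unity, and its other nonzero elements have height at least some $c_1(k)>0$. Put $R=\lfloor2\rho/c_1\rfloor+1$. If two elements of $\mathcal U(\rho)$ have quotient $\zeta y^R$, with $\zeta$ a root of unity and $y\in K$, then $h(y)<c_1$. So their quotient is a root of unity. The group generated has at most $R^{1/s}$ classes modulo torsion and $R$-th powers, and the bound follows.

(b) We may assume that $\mathcal U(\rho)$ contains an element of infinite order. Some power $x$ of it has $2\rho<h(x)\le3\rho$. The sets $x^j\mathcal U(\rho)$ with $0\le j\le c_0L/(6\rho)$ are disjoint and lie in $\mathcal U(c_0L)$. ∎

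Henceforth $\mathcal U$ denotes this group for $K=F$ and $s=\sigma$.

For a fractional ideal $\mathfrak r=\mathfrak u/\mathfrak v$ in lowest terms, put $H(\mathfrak r)=N(\mathfrak{uv})$. Put $H(r)=H(r\mathcal O)$ for $r\in F^\times$. Since $F$ has only one infinite place, $d\,h(r)=\log\max(N\mathfrak u,N\mathfrak v)$ when $r\mathcal O=\mathfrak u/\mathfrak v$.

Let $\mathcal C$ be any coset of $\mathcal U$ in $F^\times$. It contains $O((\log2X)^{1/\sigma})$ elements with $H(r)\le X$ and $h(r)\le Lp^{-\sigma}/2$: divide them by one of their number and apply Lemma 4(a). Dyadic summation gives, uniformly in $\mathcal C$ and $P\ge1$,
$$\sum_{\substack{r\in\mathcal C,\ H(r)\ge P\\ h(r)\le Lp^{-\sigma}/2}}H(r)^{-1/3}\ll P^{-1/4}. \tag{8}$$

**Lemma 5.** *Fix $\varepsilon>0$. For each $x\in G$, there are $O(p^\varepsilon)$ elements $\eta\in G$ satisfying a congruence*
$$m_1+m_2x+m_3\eta\equiv0\pmod q$$
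*with $m_i\in\mathcal O$, $Nm_i\le p^{401}$ and $m_3\ne0$.*

*Proof.* Choose one congruence for each such $\eta$, and put $\ell_\eta(T)=-(m_1+m_2T)/m_3$. Then $|\ell_\eta(x)-\eta|_p\le q^{-1/2}$.

If $\ell_\eta=r\ell_{\eta'}$ with $r\in F^\times$, then $r\in\mathcal U(O(\log p))$ and $\eta(r)=\eta/\eta'$. By Lemma 4(a), each proportionality class accounts for at most $(\log p)^{O(1)}$ values of $\eta$. We may therefore assume that there are more than $p^{\varepsilon/2}$ classes.

Choose one representative from each nonconstant class, and put $k=\lceil4/\varepsilon\rceil$. There are more than $p$ sets of $k$ representatives, so two different sets have the same product in $G$. Let $R\in F[T]$ be the difference of the corresponding products of the $\ell_\eta$. It is nonzero by unique factorization. It has degree at most $k$, its coefficients have height $O(\log p)$, and $|R(x)|_p\le q^{-1/2}$.

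The leading coefficient of $R$ has $p$-adic absolute value at least $p^{-O(1)}$. So $R$ is nonconstant and has a root $\vartheta\in\overline{\mathbb Q}_p$ with $|x-\vartheta|_p\le q^{-1/(3k)}$. This root has height $O(\log p)$.

For every $\eta$ being counted, $\ell_\eta(\vartheta)\in F(\vartheta)$ now has height $O(\log p)$ and lies within $q^{-1/(4k)}$ of $\eta$. Lemma 4(a), with $K=F(\vartheta)$ and $s=1/(4k)$, bounds the number of such $\eta$ by $(\log p)^{O(1)}$. ∎

## 4. The second moment

**Proposition 6.** $\mathbb E^*|S|^2\ll pL$.

*Proof.* **Reduction to congruence sums.** Split the integral defining $\varphi_n$ at $T_0=1/(q\sqrt\kappa)$. By (3), $S(g)=S^+(g)\pm S^+(g_0g^{-1})$, where $S^+$ is the contribution of $T\ge T_0$. By (7), it suffices to prove, for each $\mathfrak a=\mathfrak a_i$, that
$$\mathbb E\,\Big|\sum_{\eta\in G}\sum_{0\ne\xi\in\mathfrak a^{-1}}c(\xi\mathfrak a)V\big(T_0N(\xi\mathfrak a)\big)e_q(\xi\eta a)\Big|^2\ll pL.$$

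Let $X_0\asymp q(\log p)^3$ be a power of $2$. By orthogonality and (4), a block $X/2<N\xi\le X$ with $X>X_0$ has $L^2$-norm
$$\ll p(X/q)^{1/2}\exp\big(-c_2\sqrt{X/q}\big)$$
for a constant $c_2>0$. These norms sum to $o(1)$.

For $\eta\in G$ put
$$\Lambda_\eta=\{(\xi,\xi')\in\mathfrak a^{-1}\times\mathfrak a^{-1}:\xi\equiv\eta\xi'\pmod q\}.$$
This is an $\mathcal O$-module, and a lattice of rank $2d$ and covolume $\asymp q$. After expanding the square, it remains to show that
$$\sum_{\eta\in G}\ \sum_{\substack{(\xi,\xi')\in\Lambda_\eta\\0<N\xi,\,N\xi'\le X_0}}|c(\xi\mathfrak a)c(\xi'\mathfrak a)|\ll L. \tag{9}$$

**Diagonal pairs.** Call a pair in $\Lambda_\eta$ *diagonal* if $r=\xi/\xi'$ satisfies $|r-\eta|_p\le q^{-\sigma}$ and $H(r)\le p^{100}$. Then $r\in\mathcal U$, and $r$ determines $\eta$. If $r\mathcal O=\mathfrak u/\mathfrak v$ in lowest terms, then $\xi\mathfrak a=\mathfrak{un}$ and $\xi'\mathfrak a=\mathfrak{vn}$ with $\mathfrak n$ integral. By (6) and (8), diagonal pairs contribute $O(L)$ to (9).

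For powers of two $1\le X,Y\le X_0$, let $\mathcal P$ be the set of non-diagonal pairs in $\Lambda_\eta$ with $0<N\xi\le X$ and $0<N\xi'\le Y$. Put $U=\sqrt{XY}$ and
$$R_\eta(X,Y)=\frac1U\sum_{\mathcal P}|\lambda(\xi\mathfrak a)\lambda(\xi'\mathfrak a)|.$$
We must show that $\sum_{\eta,X,Y}R_\eta(X,Y)\ll L$.

Each coordinate of a pair determines the other up to $O((\log p)^3)$ choices. So for any function $A\ge0$ on ideals, Cauchy–Schwarz gives
$$\sum_{\mathcal P}A(\xi\mathfrak a)A(\xi'\mathfrak a)\ll(\log p)^3\Big(\sum_{N\mathfrak m\le X}A(\mathfrak m)^2\Big)^{1/2}\Big(\sum_{N\mathfrak m\le Y}A(\mathfrak m)^2\Big)^{1/2}. \tag{10}$$
This remains true if the diagonal pairs are included.

**Small boxes: $U\le qp^{-50}$.** We claim that $|\mathcal P|\ll Up^{-50}$.

Suppose first that $\mathcal P$ contains two $F$-independent vectors. Multiplying them by a $\mathbb Z$-basis of $\mathcal O$ shows that all successive minima with respect to the box are $O(1)$. Hence $|\mathcal P|\ll U^2/q$.

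Otherwise all pairs have the same ratio $r$. If $H(r)>p^{100}$, then
$$|\mathcal P|\ll\min(X/N\mathfrak u,\,Y/N\mathfrak v)\le Up^{-50}.$$
If $H(r)\le p^{100}$, then $|r-\eta|_p>q^{-\sigma}$. This forces $\mathfrak p^{\lceil n/2\rceil}$ to divide both coordinates, so $|\mathcal P|\ll Uq^{-1/2}$. The claim follows.

By Hölder's inequality, (4), and (10) with $A=\tau^3$,
$$R_\eta(X,Y)\ll U^{-1}(Up^{-50})^{2/3}\big(UL^{63}(\log p)^3\big)^{1/3}\ll p^{-12}.$$
There are $O(pL^2)$ triples $(\eta,X,Y)$, so the small boxes contribute $o(1)$.

**Large boxes: $U>qp^{-50}$.** Here $X,Y\ge qp^{-101}$, so there are $O((\log p)^2)$ choices of $(X,Y)$. Put
$$z=\exp(L^{0.999}),\qquad D=\exp(L^{0.9995}).$$

Call $\eta$ *skew* if $\Lambda_\eta$ has a nonzero vector with both norms at most $D^{20}$. Both coordinates of such a vector are nonzero. Their ratio $r$ lies in $\mathcal U(20\log D)$ and has $\eta(r)=\eta$. By Lemma 4(b), there are $O(pL^{-1/2000})$ skew elements. For each of them, (10) with $A=|\lambda|$ gives $R_\eta(X,Y)\ll(\log p)^3$.

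Now suppose that $\eta$ is not skew. Call an ideal *smooth* if all its prime factors satisfy $\mathfrak l\ne\mathfrak p$ and $N\mathfrak l\le z$. Write $\mathfrak m=\mathfrak m_1\mathfrak m_2$, where $\mathfrak m_1$ is the largest smooth divisor, and put $A(\mathfrak m)=|\lambda(\mathfrak m_1)|^{3/2}$. We claim that
$$\sum_{\mathcal P}A(\xi\mathfrak a)A(\xi'\mathfrak a)\ll\frac{U^2}q(\log z)^{-1/18}. \tag{11}$$
By positivity we may include the diagonal pairs.

Write $A=1*u$. The multiplicative function $u$ is supported on smooth ideals, and $|u|\le\tau^2$. By Rankin's trick, for every fixed $k$,
$$\sum_{\mathfrak b\text{ smooth},\ N\mathfrak b>D}\frac{\tau(\mathfrak b)^2}{N\mathfrak b}\le D^{-1/\log z}\prod_{N\mathfrak l\le z}\Big(1+O\Big(\frac1{N\mathfrak l}\Big)\Big)\ll_k p^{-k}. \tag{12}$$

Put $A_D(\mathfrak m)=\sum_{\mathfrak b\mid\mathfrak m,\,N\mathfrak b\le D}u(\mathfrak b)$. Both $A$ and $|A_D|$ are at most $\tau^3$, and $A_D(\mathfrak m)=A(\mathfrak m)$ unless $N\mathfrak m_1>D$. By (12), the number of pairs with such an exceptional coordinate is $O_k(qp^{-k})$ for every $k$. By Cauchy–Schwarz, (4) and (10), replacing $A$ by $A_D$ in (11) therefore costs $O(qp^{-200})$. This is acceptable because $U^2/q>qp^{-100}$.

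In the maximum norm, the first minimum of $\Lambda_\eta$ exceeds $D^{20/d}$. Minkowski's theorem then bounds its last minimum by $O((q/D^{20})^{1/d})$. For $d=2$ we use here that the third and fourth minima of an $\mathcal O$-module are comparable.

Let $\mathfrak b,\mathfrak b'$ be smooth of norm at most $D$. The conditions $\mathfrak b\mid\xi\mathfrak a$ and $\mathfrak b'\mid\xi'\mathfrak a$ define a sublattice of $\Lambda_\eta$ of index $N(\mathfrak{bb}')$, by the Chinese remainder theorem. It contains $N(\mathfrak{bb}')\Lambda_\eta$, so it has a fundamental domain of diameter
$$\ll D^2(q/D^{20})^{1/d}\ll D^{-7}\min(X,Y)^{1/d}.$$
Its number of points in the box is therefore
$$\frac{v}{N(\mathfrak{bb}')}\big(1+O(D^{-7})\big),\qquad v=\frac{\operatorname{vol}(\text{box})}{\operatorname{covol}\Lambda_\eta}\asymp\frac{U^2}q.$$
The $O((\log p)^3)$ points with a zero coordinate are absorbed by the error term.

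Sum this against $u(\mathfrak b)u(\mathfrak b')$, and complete the sums using (12). The result is
$$v\Big(\prod_{\mathfrak l\ne\mathfrak p,\ N\mathfrak l\le z}\Big(1+\frac{|\lambda(\mathfrak l)|^{3/2}-1}{N\mathfrak l}+O(N\mathfrak l^{-2})\Big)^2+O(p^{-1})\Big).$$
Now (5) proves (11).

For the remaining prime factors, write $\tau(\mathfrak m_2)^6$ as a divisor sum and use Mertens' estimate. This gives
$$\sum_{N\mathfrak m\le X}\tau(\mathfrak m_2)^6\ll X(L/\log z)^{63}=XL^{0.063},$$
and likewise for $Y$. We have $|\lambda(\mathfrak m)|\le A(\mathfrak m)^{2/3}\tau(\mathfrak m_2)$. So Hölder's inequality, (10) and (11) give
$$R_\eta(X,Y)\ll\frac1U\Big(\frac{U^2}q(\log z)^{-1/18}\Big)^{2/3}\big(UL^{0.063}(\log p)^3\big)^{1/3}=\Big(\frac Uq\Big)^{1/3}L^{-0.016}\log p.$$

Since $U/q\ll(\log p)^3$, the large boxes contribute $O(pL^{-1/2000}(\log p)^5)$ in total, including the skew elements. This is $O(L)$ because $(1-\delta)(1+1/2000)>1$. So (9) holds. ∎

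## 5. A test function

Put
$$J=Lp^{-2\sigma},\qquad Q=e^J,\qquad\rho=6J\log p.$$
Then $Q=q^{o(1)}$, the number $Q$ exceeds every fixed power of $p$, and $\rho\le Lp^{-\sigma}$.

### 5.1. Clusters

For $\eta\in G$ put $\|\eta\|=\min\{h(r):r\in\mathcal U,\ \eta(r)=\eta\}$. Then $\|\eta/\eta'\|$ is a pseudometric on $G$. There is a set $B\subset G$ with $|B|\ge|G|/2$, partitioned into *clusters*, with two properties:

* each cluster $C$ has a centre $\eta_C$ such that $\|\eta/\eta_C\|\le\rho$ for all $\eta\in C$;
* elements $\eta,\eta'$ of different clusters satisfy $\|\eta/\eta'\|>4J$.

We construct it by the standard ball-growing procedure. Pick a point not yet removed, and let $C_k$ be the set of remaining points within distance $4Jk$ of it. Take the least $k\ge0$ with $|C_{k+1}|\le2|C_k|$; it satisfies $2^k\le p$. Keep $C_k$ as a cluster, remove $C_{k+1}$, and repeat.

### 5.2. Removing Euler factors

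By Lemma 4(a), the group generated by $\mathcal U(\rho)$ has rank at most $1/\sigma$. So there is a set $\Sigma_1$ of at most $1/\sigma$ primes such that any element of this group with valuation zero throughout $\Sigma_1$ lies in $\mathcal O^\times$. We choose these primes among those occurring in elements of $\mathcal U(\rho)$. They differ from $\mathfrak p$ and have norm at most $e^{2\rho}=q^{o(1)}$.

Let $P$ be a constant, to be fixed in Proposition 7. Put
$$\Sigma=\Sigma_1\cup\{\mathfrak l:N\mathfrak l\le P\},\qquad\Sigma'=\Sigma\cup\{\mathfrak p\}.$$
Let $c_\Sigma$ agree with $c$ on ideals prime to $\Sigma$ and vanish elsewhere, and define $c_{\Sigma'}$ likewise. The Euler product gives $c_\Sigma=\beta*c$, where $\beta$ is supported on divisors of $\prod_{\mathfrak l\in\Sigma}\mathfrak l^2$ and $\sum|\beta|\le3^{|\Sigma|}$. The analogous statement holds for $\Sigma'$.

For $\mathfrak b$ in the support of $\beta$, let $y_{\mathfrak b}$ be a finite idele generating $\mathfrak b$, with $\mathfrak p$-component $1$. Define
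$$S^\Sigma(g)=\sum_{\mathfrak b}\beta(\mathfrak b)S(gy_{\mathfrak b}^{-1}). \tag{13}$$

### 5.3. Definition and correlation

Put $M=M_{\Sigma'}(Q)$. By multiplicativity and (4), $M\asymp_P J$. Choose $\mathfrak a=\mathfrak a_{i_0}$ whose ideal class contributes at least $M/h_F$ to $M$, and put $t=t_{i_0}$.

Fix a smooth function $\omega\ge0$, compactly supported in $(1/2,2)$, with $\sum_{j\in\mathbb Z}\omega(x/2^j)=1$ for $x>0$. For $m\in\mathfrak a^{-1}\setminus\{0\}$ put
$$b(m)=c_{\Sigma'}(m\mathfrak a)\sum_{2p^{200}\le2^j\le Q/2}\omega(Nm/2^j).$$
The function $b$ is real and even. It is supported on elements $m\in\mathcal O$ prime to $\mathfrak p$ with $p^{200}\le Nm\le Q$. The sum over $j$ equals $1$ when $4p^{200}\le Nm\le Q/4$. Hence, by (4),
$$\sum_m|b(m)|\ll Q^{2/3},\qquad \sum_mc(m\mathfrak a)b(m)\ge\frac M{h_F}-O(\log p)\ge\frac M{2h_F}. \tag{14}$$

Define real functions on $\mathbb Z/q$ by
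$$Z(a)=\sum_mb(m)e_q(mta),\qquad Z_A(a)=\sum_{\eta\in A}Z(\eta a)\quad(A\subset G).$$
All frequencies are prime to $p$ and $n\ge2$, so $\mathbb E^*Z_B=0$.

**Proposition 7.** *If $P$ is a sufficiently large constant, then $|\mathbb E^*(S^\Sigma Z_B)|\gg pJ$.*

*Proof.* Since $S^\Sigma$ is $G$-invariant, it suffices to show that $|\mathbb E^*(S^\Sigma Z)|\gg J$. In the term of (13) indexed by $\mathfrak b$, split the integral at $T=q^{-3/2}N\mathfrak b$.

By (3), the lower parts become integrals from $q^{-1/2}/(\kappa N\mathfrak b)=q^{-1/2-o(1)}$ to infinity. By (7) and (4), together they form a linear combination of functions $e_q(ua^{-1})$ whose coefficients have absolute sum at most $q^{1/4+o(1)}$. The Kloosterman bound states that
$$\Big|\sum_{a\in(\mathbb Z/q)^\times}e_q(ua^{-1}+va)\Big|\le(n+1)\sqrt q\qquad(p\nmid v).$$
So the lower parts contribute at most $q^{-1/4+o(1)}$.

By (2) and the evenness of $b$, the upper parts contribute
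$$\frac1w\sum_{i,\eta,\xi,m}c_\Sigma(\xi\mathfrak a_i)\,V\big(q^{-3/2}N(\xi\mathfrak a_i)\big)\,b(m)\ \mathbb E^*e_q\big((\xi t_i\eta-mt)a\big).$$
The last average has absolute value at most $1$. It vanishes unless $\xi t_i\eta\equiv mt\pmod{q/p}$.

Fix $i,\eta,m$ and sum dyadically over $N\xi>Q^3$ in this residue class, using $|c(\mathfrak m)|\ll N\mathfrak m^{-5/12}$. The sum of $|c_\Sigma|V$ is $\ll Q^{-5/4}+pq^{-1/8}\ll Q^{-1}$. By (14), these terms contribute $O(pQ^{-1/3})=o(1)$ in total.

In the remaining terms put $r=\xi/m$, so that $h(r)\le3J$. For fixed $i$, the congruence places all these $r$ in one coset of $\mathcal U$, and $r$ determines $\eta$. Put $\mathfrak r=r\mathfrak a_i\mathfrak a^{-1}$. Then $\xi\mathfrak a_i=m\mathfrak a\mathfrak r$ and $H(\mathfrak r)\asymp H(r)$.

The terms with $\mathfrak r=\mathcal O$ are exactly those with $i=i_0$, $r\in\mathcal O^\times$ and $\eta=r^{-1}$. They contribute
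$$(1+o(1))\sum_mc(m\mathfrak a)b(m).$$
In any other nonzero term, $\mathfrak r$ is prime to $\Sigma$, so $H(\mathfrak r)>P$. By (6) for $\Sigma'$ and by (8), these terms contribute $O(P^{-1/4}M)$, with an implied constant independent of $P$. Fix $P$ so that this is at most $M/(4h_F)$, and apply (14). ∎

## 6. The fourth moment

**Lemma 8.** *For finitely many real functions $Y_j$ on $\mathbb Z/q$,*
$$\Big\|\sum Y_j\Big\|_4^4\ll\Big(\sum\|Y_j\|_4^2\Big)^2+\Big|\sum_{j_1,\dots,j_4\text{ distinct}}\mathbb E\,Y_{j_1}Y_{j_2}Y_{j_3}Y_{j_4}\Big|.$$

*Proof.* Put $\pi_k=\sum Y_j^k$. By Newton's identity, the pointwise sum over distinct indices is
$$\pi_1^4-6\pi_1^2\pi_2+3\pi_2^2+8\pi_1\pi_3-6\pi_4.$$
Since $|\pi_3|\le\pi_2^{3/2}$ and $\pi_4\le\pi_2^2$, this is at least $\frac12\pi_1^4-O(\pi_2^2)$. Take averages and use $\|\pi_2\|_2\le\sum\|Y_j\|_4^2$. ∎

**Proposition 9.** $\|Z_B\|_4^4\ll p^{2+\sigma}J^2$.

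*Proof.* For $\boldsymbol\eta\in G^4$ put
$$I(\boldsymbol\eta)=\mathbb E\prod_{i=1}^4Z(\eta_ia)=\sum_{m_1\eta_1+\dots+m_4\eta_4\equiv0\ (q)}\ \prod_{i=1}^4b(m_i).$$

**Step 1: $\|Z\|_4^2\ll J$.** Since $\mathbf f$ is bounded, (1) gives
$$\sum_{m\in F^\times}c(m\mathfrak c)W(Nm/X)\psi(mx)\ll1$$
uniformly in the fractional ideal $\mathfrak c$, in $X>0$ and in $x\in\mathbb A$. The function $u\mapsto\omega(|u|^d)/W(|u|^d)$ is smooth and compactly supported on $F_\infty$, so it has an integrable Fourier transform. Integrating against this transform in $x_\infty$ shows that the bound also holds with $\omega$ in place of $W$.

Since $c_{\Sigma'}$ is the convolution of $c$ with a function of bounded $\ell^1$-norm, the bound holds for $c_{\Sigma'}$ too. Thus each of the $O(J)$ dyadic pieces of $Z$ is uniformly bounded.

Separate the pieces according to $j$ modulo $10$. Take frequencies $m_1,\dots,m_4$ from four distinct pieces in one class. One exceeds the sum of the others in absolute value. So their sum is nonzero, and it has norm less than $q$. The mixed moments in Lemma 8 therefore vanish, which proves the claim. By Hölder's inequality it follows that
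$$I(\boldsymbol\eta)\ll J^2\quad\text{for every }\boldsymbol\eta. \tag{15}$$

**Step 2: $\|Z_C\|_4^2\ll|C|J$ for each cluster $C$.** For $\eta\in C$ choose $r_\eta\in\mathcal U(\rho)$ with $\eta(r_\eta)=\eta/\eta_C$.

Suppose that $\eta_1,\dots,\eta_4\in C$, and that the valuations $v_{\mathfrak l}(r_{\eta_i})$ are distinct for some $\mathfrak l\in\Sigma_1$. We claim that $I(\boldsymbol\eta)=0$. A nonzero term would give $|\sum m_ir_{\eta_i}|_p\le q^{-\sigma}$. This sum has height $O(\rho)=o(L)$, so it is zero by Liouville's inequality. But $v_{\mathfrak l}(m_i)=-v_{\mathfrak l}(\mathfrak a)$ for every $i$. The four summands therefore have distinct valuations, a contradiction.

Partition $C$ successively according to $v_{\mathfrak l}(r_\eta)$ for $\mathfrak l\in\Sigma_1$, and apply Lemma 8 at each stage. There are boundedly many stages. By the choice of $\Sigma_1$, each final part has at most $w$ elements. Step 1 now gives the claim.

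Apply Lemma 8 once more, to the functions $Z_C$. It remains to prove that
$$\sum_{\boldsymbol\eta}|I(\boldsymbol\eta)|\ll p^{2+\sigma}J^2, \tag{16}$$
where $\eta_1,\dots,\eta_4$ lie in four distinct clusters.

**Step 3: relations between distinct clusters.** Fix such an $\boldsymbol\eta$. A *relation* is a vector $\mathbf m\in\mathcal O^4$ with $\sum m_i\eta_i\equiv0\pmod q$. Its *size* is $\max Nm_i$.

Every nonzero relation of size at most $Q^4$ has at least three nonzero coordinates. Exactly one is impossible because $Q^4<q$. Exactly two would give $\|\eta_i/\eta_j\|\le4J$ for some $i\ne j$, contrary to the separation of clusters. This has two consequences.

1. A relation of size at most $Q$ is determined by any two of its coordinates.
2. The relations of size at most $Q$ span an $F$-space of dimension at most $2$. Indeed, from three independent ones we could eliminate two coordinates and obtain a nonzero relation of size $O(Q^3)$.

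Call $\boldsymbol\eta$ *special* if it has two $F$-independent relations of size at most $p^{200}$.

**Step 4: special quadruples.** Eliminating the fourth coordinate gives a nonzero relation $(m_1,m_2,m_3,0)$ of size at most $p^{401}$. By Step 3, $m_3\ne0$. Given $\eta_1$ and $\eta_2$, Lemma 5 with $x=\eta_2/\eta_1$ leaves $O(p^{\sigma/2})$ choices for $\eta_3$. The same holds for $\eta_4$.

So there are $O(p^{2+\sigma})$ special quadruples. By (15), their contribution satisfies (16).

**Step 5: the other quadruples.** Split the sum defining $I(\boldsymbol\eta)$ into $O(J^4)$ dyadic boxes $X_i/2<Nm_i\le X_i$. In a given box, relabel so that $X_1\ge X_2\ge X_3\ge X_4\ge p^{200}$. Let $\mathcal R$ be the set of relations of size at most $Q$ in the box.

By consequence 1, $|\mathcal R|\ll X_3X_4\le X_2^2$.

By consequence 2, $\mathcal R$ lies in a lattice of relations of rank at most $2d$. In the maximum norm, all its successive minima are at least $1$. Since $\boldsymbol\eta$ is not special, all minima after the first $d$ exceed $p^{200/d}$. Hence
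$$|\mathcal R|\ll X_1(1+X_1p^{-200})\ll X_1^2p^{-200}.$$
The geometric mean of the two bounds gives $|\mathcal R|\ll X_1X_2p^{-100}$.

Write $\lambda_i=|\lambda(m_i\mathfrak a)|$. Hölder's inequality, consequence 1 and (4) give
$$\sum_{\mathcal R}\lambda_1\lambda_2\lambda_3\lambda_4\le|\mathcal R|^{1/4}\Big(\sum_{\mathcal R}\lambda_1^4\lambda_2^4\Big)^{1/4}\Big(\sum_{\mathcal R}\lambda_3^2\lambda_4^2\Big)^{1/2}\ll p^{-25}J^{15/2}\sqrt{X_1X_2X_3X_4}.$$
Since $|b(m_i)|\ll\lambda_i/\sqrt{X_i}$ and $J\le p$, summing over the boxes gives $I(\boldsymbol\eta)\ll p^{-13}$. There are fewer than $p^4$ quadruples, so (16) follows. ∎

## 7. Proof of Theorem 3

Suppose that $\Theta_n\equiv k\pmod p$ identically, where $k\in\mathbb Z$ and $|k|<p/2$. Then $S$ takes values in $\Omega(k+p\mathbb Z)$. Thus $|S|\ge|\Omega k|$ everywhere, and $|S|\ge|\Omega|p/2$ wherever $S\ne\Omega k$.

By Proposition 6, the function $S-\Omega k$ has mean square $O(pL)$. By Chebyshev's inequality, it is supported on a set of density $O(L/p)=O(p^{-\delta})$.

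The function
$$S_0=S^\Sigma-\Omega k\sum_{\mathfrak b}\beta(\mathfrak b)$$
is a linear combination of boundedly many translates of $S-\Omega k$, with bounded coefficients. So it has the same two properties. Since $\mathbb E^*Z_B=0$, Proposition 7, Hölder's inequality and Proposition 9 give
$$pJ\ll|\mathbb E^*(S_0Z_B)|\le\big(\mathbb E^*|S_0|^2\big)^{1/2}\big(\mathbb E^*Z_B^4\big)^{1/4}\big(\mathbb E^*\mathbf 1_{S_0\ne0}\big)^{1/4}\ll p\sqrt{LJ}\;p^{(\sigma-\delta)/4}.$$
As $J/L=p^{-2\sigma}$, this says that $p^{\delta/4}\ll p^{5\sigma/4}=p^{\delta/16}$. That is false for large $p$. ∎
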